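\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Computing $L$-functions beyond the square root barrier]{Computing Rankin--Selberg and symmetric square $L$-functions beyond the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1$ and $f_2$ be fixed holomorphic or Maass newforms.
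We give a deterministic algorithm that computes $L(\frac12+it,f_1\times f_2)$ and $L(\frac12+it,\sym^2f_1)$, to within any fixed negative power of $t$, in
\[
 O(t^{4/3+\ve})
\]
bit operations. The approximate functional equation gives the exponents $2$ and $3/2$ respectively.
To our knowledge, this is the first power saving over the square root of the conductor for a cuspidal $L$-function of degree greater than two.
We also compute $L(\frac12+it,f_1)$ in $O(t^{2/3+\ve})$ operations, improving the exponent $7/8$ of Vishe.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Degrees three and four}

Let $L(s)$ be a fixed automorphic $L$-function of degree $d$.
Its analytic conductor at $s=\frac12+it$ has order $t^d$, and the approximate functional equation evaluates $L(\frac12+it)$ in
\[
 O(t^{d/2+\ve})
\]
operations; see Rubinstein \cite{Rub05}.
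A basic problem, which is the computational counterpart of subconvexity, is to obtain a single value with an exponent smaller than $d/2$.

For the Riemann zeta function, Sch\"onhage \cite{Sch90} lowered the exponent from $1/2$ to $3/8$.
Heath-Brown obtained $1/3$ (see \cite{Hia11}), and Hiary \cite{Hia11} obtained $4/13$.
For $d=2$, Vishe \cite{Vis13} lowered the exponent from $1$ to $7/8$ for holomorphic and Maass cusp forms.
For cuspidal $L$-functions of degree $d\ge3$ we know of no earlier power saving.
The algorithms of Odlyzko and Sch\"onhage \cite{OS88} and Booker \cite{Boo06} reduce the average cost of many values, but not the cost of one value.

By a \emph{newform} we mean a normalized cuspidal newform of any level and character, which is either holomorphic of integral weight or a Maass form of weight zero.
We count bit operations on a random access machine.
For Maass forms, the Laplace eigenvalue, the first $\lceil\log^2t\rceil$ Fourier coefficients at each cusp, and the finitely many constants in the bad Euler factors and the functional equation are regarded as input, given to $\lceil\log^2t\rceil$ binary digits.
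For holomorphic forms these data can be generated in time polynomial in $\log t$.

We solve the problem for Rankin--Selberg convolutions and for symmetric squares.

\begin{theorem}\label{thm:main}
Fix newforms $f_1,f_2$ and numbers $A,\ve>0$.
There is a deterministic algorithm which, given $t\ge2$, computes
\[
 L(\tfrac12+it,f_1\times f_2)\qquad\text{and}\qquad L(\tfrac12+it,\sym^2f_1)
\]
with error at most $t^{-A}$ in $O(t^{4/3+\ve})$ operations.
\end{theorem}

For $f_1\times f_2$ the cost is essentially the cube root of the conductor.
Our argument does not cover general cusp forms on $\GL_3$ or $\GL_4$, and we claim no uniformity in the forms.

\begin{table}[ht]
\begin{tabular}{c|c|c|c}
$L$-function & $d$ & best exponent known to us & this paper\\
\hline
$L(s,f)$ & $2$ & $7/8$ \cite{Vis13} & $2/3$\\
$L(s,\sym^2f)$ & $3$ & $3/2$ \cite{Rub05} & $4/3$\\
$L(s,f_1\times f_2)$ & $4$ & $2$ \cite{Rub05} & $4/3$
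\end{tabular}
\vspace{1em}
\caption{Exponents of $t$ in the cost of one value, when the $L$-function does not factor.}
\end{table}

We start from the Rankin--Selberg integral over closed horocycles and cut it into about $t$ pieces.
Automorphy moves every piece close to one of $O(\log t)$ standard positions, at the price of a M\"obius change of variable.
The oscillation of the new integrand depends on only one of the three parameters of this transformation.
Treating that parameter as a third variable turns the sum over all the pieces into a few trilinear forms
\begin{equation}\label{eq:model}
 \iiint W(\mathbf u)\left(\frac{u_2-u_1}{(1-u_1u_3)(1-u_2u_3)}\right)^{it}\dd\mu_1(u_1)\dd\mu_2(u_2)\dd\mu_3(u_3),
\end{equation}
where each $\mu_i$ has about $t$ atoms.
Our main tool is an algorithm that evaluates such a form in $O(t^{4/3+\ve})$ operations.

The idea of cutting a period integral into pieces, and sharing work between pieces that are close modulo the group, is due to Vishe \cite{Vis13}.
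It is related to the approach of Venkatesh \cite{Ven10} to subconvexity.
The kernel in \eqref{eq:model} is, in other coordinates, the oscillating part of the model trilinear functional used by Bernstein and Reznikov \cite{BR10}.
The cube root of the conductor also appears in the Weyl bound for triple products of Blomer, Jana and Nelson \cite{BJN23}.
We use none of the estimates of these papers.

\subsection{Degree two}

A linear version of the same argument applies to the standard $L$-function.

\begin{theorem}\label{thm:two}
Fix a newform $f$ and numbers $A,\ve>0$.
There is a deterministic algorithm which, given $t\ge2$, computes $L(\frac12+it,f)$ with error at most $t^{-A}$ in $O(t^{2/3+\ve})$ operations.
\end{theorem}

The cost is again the cube root of the conductor.
This parallels the Weyl bound of Good \cite{Goo82}, which Jutila \cite{Jut87} reproved by applying modular transformations to short pieces of the Dirichlet series.
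As in \cite{Vis13} and in the work of Booker and Then \cite{BT18}, we integrate $f$ along a ray close to the real axis, so that the archimedean factor is not exponentially small.

\subsection*{Overview of the paper}

Section~\ref{sec:trilinear} contains the algorithm for oscillatory trilinear forms, and involves no automorphic forms.
In Section~\ref{sec:moving} we express a cusp form on any piece of a horocycle through a short list of standard functions.
We prove Theorem~\ref{thm:main} in Section~\ref{sec:rankin} and Theorem~\ref{thm:two} in Section~\ref{sec:two}.

\subsection*{Notation}

We may assume that $t$ is large, and we write $e(x)=\exp(2\pi ix)$.
Each occurrence of $\ve$ stands for a fixed positive multiple of one arbitrarily small parameter.
The letter $C$ denotes a constant depending only on the forms.
Implied constants are independent of $t$ and uniform in the families of functions that we construct.

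A quantity is \emph{negligible} if it is $O_B(t^{-B})$ for every $B$.
To \emph{compute} a number means to find it with error $O(t^{-B})$, where the constant $B$ is as large as we please.
Errors are only ever amplified by fixed powers of $t$, so arithmetic with $O(\log^2t)$ digits suffices.
We call a function \emph{cheap} if each of its values can be computed in $O(t^\ve)$ operations.
A \emph{weight} is a cheap smooth function $W$ on $\RR^n$, supported in a bounded set independent of $t$, such that
\[
 \partial^{\mathbf j}W\ll_{\mathbf j}t^{C+\ve|\mathbf j|}
\]
for every multi-index $\mathbf j$.
We fix a cheap smooth function $\chi$, supported in $(-1,1)$, with $\sum_{p\in\ZZ}\chi(x-p)=1$.

\section{Oscillatory trilinear forms}\label{sec:trilinear}

Let $M$ be an integer with $t^{1/6}\le M\le t$.
By a \emph{discrete measure} we mean a sum $\mu=\sum_jc_j\delta_{x_j}$ of point masses on $\RR$, given as a list of $O(M^3t^\ve)$ terms with $x_j\ll1$ and $c_j\ll t^C$.
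A \emph{phase} for a weight $W$ is a real smooth function, defined at all points within a fixed distance of the support of $W$, whose derivatives of each order are $O(1)$.
We require its derivatives of order at most two to be cheap.

Our aim in this section is the following result.

\begin{proposition}\label{prop:forms}
Let $X\asymp M^3$.
\begin{enumerate}
\item[(i)] Let $\mu$ be a discrete measure. After a precomputation of $O(M^4t^\ve)$ operations depending only on $\mu$, the integral
\[
 \int W(x)e(X\phi(x))\dd\mu(x)
\]
can be computed in $O(Mt^\ve)$ operations for any weight $W$ and phase $\phi$.
\item[(ii)] Let $\mu_1,\mu_2,\mu_3$ be discrete measures, let $W$ be a weight on $\RR^3$, and let $\Psi$ be a phase with $|\partial_i\partial_j\Psi|\gg1$ for all $i\ne j$. Then
\[
 \iiint W(\mathbf x)e(X\Psi(\mathbf x))\dd\mu_1(x_1)\dd\mu_2(x_2)\dd\mu_3(x_3)
\]
can be computed in $O(M^4t^\ve)$ operations.
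\end{enumerate}
\end{proposition}

We first record how to separate the variables in a weight.

\begin{lemma}\label{lem:fourier}
Fix $P>0$ and let $W$ be a weight supported in $(-P/2,P/2)^n$.
In $O(t^\ve)$ operations one can compute numbers $c_{\mathbf m}\ll t^C$ such that
\[
 W(\mathbf x)=\sum_{\substack{\mathbf m\in\ZZ^n\\|\mathbf m|\le t^\ve}}c_{\mathbf m}e(\mathbf m\cdot\mathbf x/P)
\]
on $[-P/2,P/2]^n$, up to a negligible error.
\end{lemma}

\begin{proof}
Suppose that $\partial^{\mathbf j}W\ll t^{C+\ve|\mathbf j|}$, and let $c_{\mathbf m}$ be the Fourier coefficients of the periodic extension of $W$.
Integration by parts shows that $\sum_{|\mathbf m|>t^{2\ve}}|c_{\mathbf m}|$ is negligible.
Put $R=\lceil t^{3\ve}\rceil$.
The Riemann sum for $c_{\mathbf m}$ with $R$ equally spaced points in each coordinate equals $\sum_{\mathbf l\in\ZZ^n}c_{\mathbf m+R\mathbf l}$.
For $|\mathbf m|\le t^{2\ve}$ this differs negligibly from $c_{\mathbf m}$.
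\end{proof}

For a discrete measure $\mu=\sum_jc_j\delta_{x_j}$ and an integer $p$, put $v_j=Mx_j-p$ and
\begin{equation}\label{eq:chirp}
 S_\mu(p;\xi,\eta)=\sum_{j:\,|v_j|\le1}c_j\,e(\xi v_j+\eta v_j^2).
\end{equation}
In signal processing such sums are known as a chirplet transform \cite{MH95}.
The next lemma tabulates them, using the Taylor series form of the nonuniform fast Fourier transform \cite{AD96}.

\begin{lemma}\label{lem:table}
After a precomputation of $O(M^4t^\ve)$ operations, the function $S_\mu(p;\xi,\eta)$ is cheap for $p\in\ZZ$ and real $\xi,\eta$ with $|\xi|\le M^2t^\ve$ and $|\eta|\le Mt^\ve$.
\end{lemma}

\begin{proof}
We first compute $S_\mu(p;a/4,b)$ for all integers $|a|\le M^2t^\ve$ and $|b|\le Mt^\ve$.
Only $O(M)$ values of $p$ give a nonempty sum.
Fix $p$ and $b$, and let $n_p$ be the number of terms in \eqref{eq:chirp}.
Choose a power of two $R\asymp M^2t^{2\ve}$, and write $v_j/4=(r_j+\theta_j)/R$ with $r_j\in\ZZ$ and $|\theta_j|\le1$.
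Then
\[
 e(av_j/4)=e(ar_j/R)\sum_{0\le l<L}\frac{(2\pi ia/R)^l}{l!}\theta_j^l+O_L(t^{-L\ve}),
\]
and a sufficiently large constant $L$ gives the required accuracy.
For each $l$, collect the numbers $c_je(bv_j^2)\theta_j^l$ according to $r_j$ modulo $R$ and apply a fast Fourier transform of length $R$.
This treats all $a$ in $O((n_p+M^2)t^\ve)$ operations.
Since $\sum_pn_p\ll M^3t^\ve$, summing over $p$ and $b$ gives the cost $O(M^4t^\ve)$.

For general $\xi,\eta$, write $\xi=a/4+\xi'$ and $\eta=b+\eta'$ with $|\xi'|,|\eta'|\le1$.
On $[-1,1]$ the function $e(\xi'v+\eta'v^2)$ agrees with a weight supported in $(-2,2)$.
Lemma~\ref{lem:fourier} with $P=4$ therefore writes $S_\mu(p;\xi,\eta)$ as a linear combination of the values $S_\mu(p;(a+m)/4,b)$ with $|m|\le t^\ve$.
These can be read from the table.
\end{proof}

The following lemma will handle the terms of the phase that involve two different variables.

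\begin{lemma}\label{lem:gauss}
Let $\kappa,\sigma$ be real with $\kappa\ll M$ and $\sigma\ll1$, and put $z=1-2i\kappa$ and $P=\log t$.
Up to a negligible error,
\[
 e(\kappa\sigma^2)=\frac{\exp(\pi\sigma^2)}{P\sqrt z}\sum_{|m|\le MP^2}\exp\Big(-\frac{\pi m^2}{zP^2}\Big)e(m\sigma/P).
\]
\end{lemma}

\begin{proof}
Poisson summation gives
\[
 \sum_{n\in\ZZ}\exp\big(-\pi z(\sigma+nP)^2\big)=\frac1{P\sqrt z}\sum_{m\in\ZZ}\exp\Big(-\frac{\pi m^2}{zP^2}\Big)e(m\sigma/P).
\]
The term $n=0$ is $\exp(-\pi\sigma^2)e(\kappa\sigma^2)$.
The other terms on the left have a negligible sum, because $\re z=1$.
The same holds for the terms with $|m|>MP^2$ on the right, because $\re(1/z)\gg M^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
Perform the precomputation of Lemma~\ref{lem:table} for each of the measures.

For (i), insert the partition of unity $\sum_p\chi(Mx-p)$.
There are $O(M)$ pieces.
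On each of them, with $v=Mx-p$, Taylor's theorem gives
\[
 X\phi(x)=c+\xi v+\eta v^2+E(v),\qquad \xi\ll M^2,\quad\eta\ll M.
\]
Since $X\asymp M^3$, every derivative of $E$ is $O(1)$ on $[-1,1]$.
Hence $\chi(v)W((p+v)/M)e(E(v))$ is a weight in $v$.
By Lemma~\ref{lem:fourier}, the piece is a linear combination of $O(t^\ve)$ sums \eqref{eq:chirp}, and each of these is cheap.

For (ii), insert $\sum_{\mathbf p}\prod_i\chi(Mx_i-p_i)$.
There are $O(M^3)$ pieces, so it suffices to compute each one in $O(Mt^\ve)$ operations.
With $\mathbf v=M\mathbf x-\mathbf p$ we have
\[
 X\Psi(\mathbf x)=c+\sum_{i=1}^3(\xi_iv_i+\eta_iv_i^2)+\beta_1v_2v_3+\beta_2v_1v_3+\beta_3v_1v_2+E(\mathbf v),
\]
where $\xi_i\ll M^2$, $\eta_i\ll M$, and every derivative of $E$ is $O(1)$.
The hypothesis on $\Psi$ gives $|\beta_i|\asymp M$.

We now complete the square, as in the algorithm of Bluestein \cite{Blu70}.
In three variables a single square accounts for all the mixed terms.
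Put
\[
 \theta_i=\frac M{\beta_i},\qquad\kappa=\frac{\beta_1\beta_2\beta_3}{2M^2},\qquad\sigma=\theta_1v_1+\theta_2v_2+\theta_3v_3.
\]
Then $\theta_i\ll1$, $\kappa\ll M$, and
\[
 \beta_1v_2v_3+\beta_2v_1v_3+\beta_3v_1v_2=\kappa\sigma^2-\kappa\sum_{i=1}^3\theta_i^2v_i^2.
\]
Apply Lemma~\ref{lem:gauss} to $e(\kappa\sigma^2)$.
The function
\[
 \chi(v_1)\chi(v_2)\chi(v_3)\,W\big((\mathbf p+\mathbf v)/M\big)\,e(c+E(\mathbf v))\exp(\pi\sigma^2)
\]
is a weight in $\mathbf v$.
By Lemma~\ref{lem:fourier} we may replace it on $[-1,1]^3$ by a sum $\sum_{|\mathbf n|\le t^\ve}c_{\mathbf n}e(\mathbf n\cdot\mathbf v/4)$.
The variables are now separated, and up to a negligible error the piece equals
\[
 \sum_{|\mathbf n|\le t^\ve}\ \sum_{|m|\le MP^2}\frac{c_{\mathbf n}}{P\sqrt z}\exp\Big(-\frac{\pi m^2}{zP^2}\Big)
 \prod_{i=1}^3S_{\mu_i}\Big(p_i;\ \xi_i+\frac{n_i}4+\frac{m\theta_i}P,\ \eta_i-\kappa\theta_i^2\Big),
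\]
with $z$ and $P$ as in Lemma~\ref{lem:gauss}.
There are $O(Mt^\ve)$ terms, and each is cheap by Lemma~\ref{lem:table}.
\end{proof}

\section{Moving a piece of a horocycle}\label{sec:moving}

Choose $N$ so that all the forms under consideration are modular for $\Gamma=\Gamma_1(N)$.
For a form $f$ of weight $k$ and $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\RR)$, put $(f|g)(\tau)=(c\tau+d)^{-k}f(g\tau)$, where $\tau$ lies in the upper half-plane $\HH$.
Write
\[
 \mathsf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
 \mathsf a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},
\]
so that $(f|\mathsf n(x)\mathsf a(y))(\tau)=y^{k/2}f(x+y\tau)$.
Let $\mathcal U$ be the set of $r\in\SL_2(\RR)$ whose entries differ from those of the identity by less than $10^{-3}$.
Then
\begin{equation}\label{eq:small}
 |r(w)-w|<0.03\qquad\text{for }r\in\mathcal U\text{ and }w\in[-4,4].
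\end{equation}

Let $t^{1/2}\le K\le t$, and fix a compact interval $\mathcal Y\subset(0,\infty)$.
The following proposition says that, up to a change of variable and slowly varying factors, $f$ has only $O(t^\ve)$ different restrictions to horocycles of length about $K$.

\begin{proposition}\label{prop:move}
There are a set $\mathcal H\subset\SL_2(\RR)$ with $\#\mathcal H\ll\log t$, an index set $\mathcal M$ with $\#\mathcal M\ll t^\ve$, and cheap functions $c_{h,m}(u)\ll t^C$ on $[-5,5]$, for $h\in\mathcal H$ and $m\in\mathcal M$, with the following property.
Given $g\in\SL_2(\RR)$ with entries $O(t^3)$, one can find $h\in\mathcal H$ and $r\in\mathcal U$ in $O(t^\ve)$ operations such that, up to a negligible error,
\begin{equation}\label{eq:move}
 (f|g)(w+iy/K)=\sum_{m\in\mathcal M}c_{h,m}(r(w))\,B_{r,m}(w,y)
\end{equation}
for $|w|\le4$ and $y\in\mathcal Y$.
Here the $B_{r,m}$ are explicit weights, and the choice of $h$ and $r$ does not depend on $f$.
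\end{proposition}

We need two simple lemmas.

\begin{lemma}\label{lem:values}
The derivatives of $f|g$ of any fixed order are bounded on compact subsets of $\HH$, uniformly in $g\in\SL_2(\RR)$.
If $g$ has entries $O(t^C)$, then $f|g$ is cheap on every fixed compact set.
\end{lemma}

\begin{proof}
Since $f$ is a cusp form, $(\im\tau)^{k/2}|(f|g)(\tau)|$ is bounded independently of $g$ and $\tau$.
The function $f|g$ is holomorphic, or is a Laplace eigenfunction with a fixed eigenvalue.
The first assertion thus follows from Cauchy's estimates or from interior elliptic estimates.
For the second, Gauss reduction moves $g\tau$ by an element of $\SL_2(\ZZ)$ to a point of imaginary part at least $1/2$, in time polynomial in $\log t$.
At that point $\lceil\log^2t\rceil$ terms of the Fourier expansion at the appropriate cusp leave a negligible error.
\end{proof}

\begin{lemma}\label{lem:net}
There is a set $\mathcal H$ of $O(\log t)$ matrices with entries $O(t^C)$ such that every $g\in\SL_2(\RR)$ with entries $O(t^3)$ can be written as $g=\gamma hr$ with $\gamma\in\Gamma$, $h\in\mathcal H$ and $r\in\mathcal U$.
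The factors can be found in $O(t^\ve)$ operations.
\end{lemma}

\begin{proof}
Gauss reduction of the point $g(i)$ gives $g=\gamma_0\mathsf n(x)\mathsf a(y)\mathsf k$, where $\gamma_0\in\SL_2(\ZZ)$, $\mathsf k$ is a rotation, $|x|\le1$ and $1/2\le y\ll t^C$.
Choose an integer $l\ge-1$ with $2^l\asymp y$.
Then
\[
 g=\gamma_0\,\mathsf a(2^l)\cdot\mathsf n(2^{-l}x)\mathsf a(2^{-l}y)\mathsf k.
\]
The product of the last three matrices lies in a fixed compact set, which is covered by finitely many translates $g_j\mathcal U$.
Reducing $\gamma_0$ modulo $N$, write $\gamma_0=\gamma\gamma_i$, where the $\gamma_i$ are fixed representatives of $\Gamma\backslash\SL_2(\ZZ)$.
We take for $\mathcal H$ the set of all the products $\gamma_i\mathsf a(2^l)g_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Write $g=\gamma hr$ as in Lemma~\ref{lem:net}, with $r=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$.
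We have
\[
 r(w+iy/K)=r(w)+\frac\zeta K,\qquad\text{where }\zeta=\frac{iy}{(cw+d)(cw+d+icy/K)},
\]
and hence
\begin{equation}\label{eq:exact}
 (f|g)(w+iy/K)=(cw+d+icy/K)^{-k}(f|h)(r(w)+\zeta/K).
\end{equation}
The point $\zeta$ lies in a fixed compact set $\mathcal Z\subset\HH$, and its derivatives with respect to $w$ and $y$ are $O(1)$.

For $|u|\le5$ we have $(f|h)(u+\zeta/K)=K^{k/2}(f|h\mathsf n(u)\mathsf a(1/K))(\zeta)$.
Multiply this function of $\zeta$ by a fixed smooth cutoff on $\HH$ which is $1$ on $\mathcal Z$.
By Lemma~\ref{lem:values} the product is a weight, uniformly in $u$ and $h$.
Lemma~\ref{lem:fourier} now gives a fixed $P$ and cheap coefficients $c_{h,m}(u)$ such that, up to a negligible error,
\[
 (f|h)(u+\zeta/K)=\sum_{\substack{m\in\ZZ^2\\|m|\le t^\ve}}c_{h,m}(u)\,e\Big(\frac{m_1\re\zeta+m_2\im\zeta}P\Big)\qquad(\zeta\in\mathcal Z).
\]
Substitute this into \eqref{eq:exact}.
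We obtain \eqref{eq:move} on taking $B_{r,m}$ to be the product of the last exponential, the factor $(cw+d+icy/K)^{-k}$, and a fixed cutoff which is $1$ on $[-4,4]\times\mathcal Y$.
\end{proof}

We shall pass from integrals to sums as follows.
Put $K'=\lceil Kt^\ve\rceil$.
If $\Phi$ is smooth with bounded support in $\RR^n$ and $\partial^{\mathbf j}\Phi\ll_{\mathbf j}t^CK^{|\mathbf j|}$, then Poisson summation and integration by parts give
\begin{equation}\label{eq:riemann}
 \int_{\RR^n}\Phi(\mathbf u)\dd\mathbf u=(K')^{-n}\sum_{\mathbf l\in\ZZ^n}\Phi(\mathbf l/K'),
\end{equation}
up to a negligible error.
Accordingly we define
\begin{equation}\label{eq:measures}
 \mu^f_{h,m}=\frac1{K'}\sum_{|l|\le5K'}c_{h,m}(l/K')\,\delta_{l/K'}.
\end{equation}
These are discrete measures for $M=\lceil K^{1/3}\rceil$, and all of them can be listed in $O(Kt^\ve)$ operations.

\section{The Rankin--Selberg integral}\label{sec:rankin}

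A newform of weight $k$ has a Fourier expansion
\begin{equation}\label{eq:expansion}
 y^{k/2}f(x+iy)=\sum_{n\ne0}\frac{\lambda_f(|n|)}{|n|^{1/2}}\mathcal W_f(ny)e(nx),
\end{equation}
where $L(s,f)=\sum_{n\ge1}\lambda_f(n)n^{-s}$.
In the holomorphic case $\mathcal W_f(y)$ is $y^{k/2}\exp(-2\pi y)$ for $y>0$ and vanishes for $y<0$.
In the Maass case $\mathcal W_f$ is even or odd, and equals $y^{1/2}K_\nu(2\pi y)$ for $y>0$, with $\nu^2\in\RR$ and $|\re\nu|<1/2$.
Thus $\mathcal W_f$ is real, and it is analytic and not identically zero on $(0,\infty)$.
If $V$ is $\mathcal W_f$, or a product of two such functions, then for some $c>0$ we have
\begin{equation}\label{eq:symbol}
 \Big(y\frac{\mathrm d}{\mathrm dy}\Big)^jV(y)\ll_j|y|^c\exp(-|y|)\qquad(j\ge0).
\end{equation}

\subsection{The archimedean factor}

For such a function $V$, fix a rational $y_0>0$ with $V(y_0)\ne0$, and put $\rho=2\pi y_0/t$.
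The function
\begin{equation}\label{eq:G}
 G(z)=\sum_\pm\int_0^\infty V(\pm\rho x)e(\mp x)x^z\frac{\mathrm dx}x
\end{equation}
is holomorphic for $\re z>-c$.

\begin{lemma}\label{lem:mellin}
Fix $\sigma>0$.
For $0\le\re z\le\sigma$ and $|\im z|\le2\log t$, the function $G(it+z)$ is cheap and satisfies
\[
 |G(it+z)|\asymp_\sigma t^{\re z-1/2}.
\]
\end{lemma}

\begin{proof}
The substitution $x=t\exp(v)/(2\pi)$ gives
\[
 G(it+z)=\Big(\frac t{2\pi}\Big)^{it+z}\sum_\pm\int_\RR a_\pm(v)\exp\big(it(v\mp\exp v)\big)\dd v,
\]
where $a_\pm(v)=V(\pm y_0\exp v)\exp(zv)$.
By \eqref{eq:symbol}, the $j$-th derivative of $a_\pm$ has $L^1$ and $L^\infty$ norm $O(\log^jt)$.
The only stationary point occurs for the upper sign at $v=0$, and it is nondegenerate.
By stationary phase \cite[Theorem~7.7.5]{Hor90} near this point, and integration by parts elsewhere, the sum of the two integrals has modulus $(2\pi/t)^{1/2}(|V(y_0)|+o(1))$.
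This proves the estimate.

Repeated integration by parts also allows us, with negligible error, to discard the lower sign and to insert a smooth cutoff to $|v|\le t^{-1/2+\ve}$.
After rescaling this interval to $[-1,1]$, the whole integrand is a weight.
Its integral is a multiple of the coefficient $c_0$ in Lemma~\ref{lem:fourier}, and so it is cheap.
\end{proof}

\subsection{An integral formula}

Let $L(s)$ be either $L(s,f_1\times f_2)$, with $d=4$, or $L(s,\sym^2f_1)$, with $d=3$.
In the second case put $f_2=f_1$.
Let $k_i$ and $\psi_i$ be the weight and character of $f_i$, and put
\[
 D(s)=\sum_{n\ge1}\lambda_{f_1}(n)\lambda_{f_2}(n)n^{-s}.
\]
We use the following standard facts, due to Jacquet \cite{Jac72} and Gelbart and Jacquet \cite{GJ78}; see also \cite[Sections~5.11 and~5.12]{IK04}.
\begin{enumerate}
\item[(a)] We have $L(s)=Z(s)D(s)$. Here $Z(s)$ is $L(2s,\psi_1\psi_2)$ if $d=4$ and $L(2s,\psi_1^2)/L(s,\psi_1)$ if $d=3$, multiplied in each case by a rational function of $p^{-s}$ with constant term $1$ for every prime $p\mid N$.
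\item[(b)] There is a factor $L_\infty(s)=q^{s/2}\prod_{j\le d}\pi^{-s/2}\Gamma((s+\kappa_j)/2)$ such that $\Lambda=L_\infty L$ is meromorphic with finitely many poles, is bounded in vertical strips away from them, and satisfies $\Lambda(s)=\omega\overline{\Lambda(1-\bar s)}$ with $|\omega|=1$.
\end{enumerate}
Fix $\sigma_0\ge2$ so large that, for $\re s\ge\sigma_0$, the series $D$ converges absolutely, $Z$ is holomorphic and bounded, and $L_\infty$ has no poles.

From now on $s=\frac12+it$.
Take $V=\mathcal W_{f_1}\mathcal W_{f_2}$ in \eqref{eq:G}.
Let $f_2^*(\tau)=\overline{f_2(-\bar\tau)}$ be the newform with the conjugate coefficients, and for $\ell>0$ define
\[
 Q(\ell)=(\rho\ell)^{(k_1+k_2)/2}\int_0^1f_1(x+i\rho\ell)\,\overline{f_2^*(x+\ell+i\rho\ell)}\dd x.
\]

\begin{proposition}\label{prop:integral}
There is a smooth function $\Omega$ on $(0,\infty)$ such that, up to a negligible error,
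\[
 L(s)=I+\omega\frac{\overline{L_\infty(s)}}{L_\infty(s)}\,\overline I,\qquad
 I=\sum_H\int_0^\infty Q(\ell)\Omega(\ell)\chi\big(\log_2(\ell/H)\big)\ell^{s-1}\frac{\mathrm d\ell}\ell.
\]
Here $H$ runs over the powers $2^l$, $l\in\ZZ$, with $t^{-1-\ve}\le H\le t^2$.
On the range $t^{-2}\le\ell\le2t^2$ we have $\ell^j\Omega^{(j)}(\ell)\ll_jt^C$, and $\Omega$ is cheap after a precomputation of $O(t^{1+\ve})$ operations.
\end{proposition}

\begin{proof}
Put
\[
 I_0=\frac1{2\pi i}\int_{(\sigma_0)}\frac{\Lambda(s+z)}{L_\infty(s)}\exp(z^2)\frac{\mathrm dz}z.
\]
Move the line to $\re z=-\sigma_0$.
The pole at $z=0$ contributes $L(s)$.
The poles of $\Lambda(s+z)$ have $\im z=-t+O(1)$ and contribute $O(\exp(-t^2/2))$.
Since $1-\bar s=s$, the functional equation shows that the integral on the new line is $-\omega\overline{L_\infty(s)I_0}/L_\infty(s)$.
Hence the formula for $L(s)$ holds with $I_0$ in place of $I$.

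Write $z=\sigma+iv$.
For $\sigma\ge\sigma_0-\frac12$ in a bounded range, Stirling's formula gives
\begin{equation}\label{eq:stirling}
 L_\infty(s+z)/L_\infty(s)\ll t^{2\sigma}\exp(4|v|),
\end{equation}
because $d\le4$.
We may therefore restrict $I_0$ to $|v|\le\log t$.
By \eqref{eq:expansion},
\[
 Q(\ell)=\sum_{n\ne0}\frac{\lambda_{f_1}(|n|)\lambda_{f_2}(|n|)}{|n|}V(n\rho\ell)e(-n\ell).
\]
Integrating term by term, we find for $\sigma=\sigma_0$ that
\[
 \int_0^\infty Q(\ell)\ell^{s+z-1}\frac{\mathrm d\ell}\ell=D(s+z)G(s+z-1).
\]
Lemma~\ref{lem:mellin} gives $|G(s+z-1)|\asymp t^{\sigma-1}$ for $|v|\le2\log t$.
Thus $I_0$ differs negligibly from $\int_0^\infty Q(\ell)\Omega(\ell)\ell^{s-2}\dd\ell$, where
\begin{equation}\label{eq:Omega}
 \Omega(\ell)=\frac1{2\pi i}\int_{\sigma_0-i\log t}^{\sigma_0+i\log t}\frac{Z(s+z)L_\infty(s+z)}{L_\infty(s)G(s+z-1)}\,\ell^z\exp(z^2)\frac{\mathrm dz}z.
\end{equation}
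In every fixed range of $\sigma\ge\sigma_0-\frac12$, and for $|v|\le2\log t$, the integrand is holomorphic and is
\begin{equation}\label{eq:integrand}
 \ll t(t\ell)^\sigma\exp(4|v|-v^2).
\end{equation}
In particular $\ell^j\Omega^{(j)}(\ell)\ll_jt(t\ell)^{\sigma_0}$ for all $\ell>0$.

If $\ell\le2t^{-1-\ve}$, replace the segment in \eqref{eq:Omega} by the other three sides of a rectangle extending far to the right.
By \eqref{eq:integrand}, the quotient $\Omega(\ell)/(t\ell)^{\sigma_0}$ is then negligible, uniformly in $\ell$.
Since $Q(\ell)\ll1$, these $\ell$ make a negligible contribution.
So do those with $\ell\ge t^2/2$, where $Q(\ell)\ll\exp(-\rho\ell)$.
Therefore $I_0-I$ is negligible.

Finally let $t^{-2}\le\ell\le2t^2$.
By \eqref{eq:integrand} we may insert into \eqref{eq:Omega} a smooth cutoff supported in $|v|<\log t$ and equal to $1$ for $|v|\le\frac12\log t$.
Cauchy's estimates show that the derivatives of the resulting integrand are $O_j(t^C)$.
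By Poisson summation, its Riemann sum with step $t^{-\ve}$ has a negligible error.
There are $O(t^\ve)$ nodes, and they do not depend on $\ell$.
At each node we precompute $Z(s+z)$ by Euler--Maclaurin summation in $O(t^{1+\ve})$ operations.
The remaining factors are cheap, by Stirling's series and Lemma~\ref{lem:mellin}.
\end{proof}

\subsection{Summing over the pieces}

It remains to bring the integral $I$ into the shape \eqref{eq:model}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We compute $I$ in Proposition~\ref{prop:integral}, taking $K=t$ and $M=\lceil t^{1/3}\rceil$.
If $\Phi$ has period $1$ and $H=2^l$, then
\[
 \int_0^1\Phi(x)\dd x=\frac1{\max(1,H)}\sum_{0\le j<1/H}\int_\RR\chi(x/H-j)\Phi(x)\dd x.
\]
Indeed, for $H\le1$ this is a partition of unity on $\RR/\ZZ$, while for $H>1$ it follows from $\sum_{n\in\ZZ}\chi((x+n)/H)=H$.
Apply this to the integral defining $Q(\ell)$, and substitute
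\[
 x=H(j+w_1),\qquad x+\ell=H(j+w_2).
\]
Then $I$ becomes a sum of $O(t^{1+\ve})$ pieces, one for each matrix $g=\mathsf n(jH)\mathsf a(H)$.
With $y=2\pi y_0(w_2-w_1)$, the piece attached to $g$ is
\begin{equation}\label{eq:piece}
 I_g=\iint(f_1|g)\Big(w_1+\frac{iy}t\Big)\overline{(f_2^*|g)\Big(w_2+\frac{iy}t\Big)}(w_2-w_1)^{it}W_g(w_1,w_2)\dd w_1\dd w_2.
\end{equation}
Here $W_g$ is the product of $\chi(w_1)\chi(\log_2(w_2-w_1))\Omega(H(w_2-w_1))$, a fixed power of $w_2-w_1$, and an explicit constant of size $O(t^C)$.
It is a weight whose derivatives are $O_{\mathbf j}(t^C)$, and on its support $|w_1|\le1$ and $\frac12\le w_2-w_1\le2$.

Let $h$ and $r=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be attached to $g$ by Proposition~\ref{prop:move}.
Change variables to $u_1=r(w_1)$ and $u_2=r(w_2)$, and put $u_g=c/a$.
Then $|u_g|\le1/100$ and
\[
 w_2-w_1=\frac{u_2-u_1}{(a-cu_1)(a-cu_2)}.
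\]
Consequently $(w_2-w_1)^{it}=a^{-2it}e(X\Psi(u_1,u_2,u_g))$, where $X=t/(2\pi)$ and
\[
 \Psi(u_1,u_2,u_3)=\log(u_2-u_1)-\log(1-u_1u_3)-\log(1-u_2u_3).
\]
By \eqref{eq:small}, the new integrand is supported in
\[
 \mathcal K=\{(u_1,u_2)\in[-4,4]^2:u_2-u_1\ge1/3\}.
\]
Its derivatives are $O_{\mathbf j}(t^{C+|\mathbf j|})$ by Lemma~\ref{lem:values}, so \eqref{eq:riemann} applies.
In the resulting sum use \eqref{eq:move} for both $f_1$ and $f_2^*$.
Up to a negligible error, this gives
\[
 I_g=\sum_{m,m'\in\mathcal M}\iint W_{g,m,m'}(u_1,u_2)e\big(X\Psi(u_1,u_2,u_g)\big)\dd\mu^{f_1}_{h,m}(u_1)\dd\overline{\mu^{f_2^*}_{h,m'}}(u_2).
\]
The function $W_{g,m,m'}$ is the product of $a^{-2it}$, $W_g$, the Jacobian and the two factors supplied by \eqref{eq:move}.
Thus it is a weight supported in $\mathcal K$.

Fix a cheap smooth function $W_0$ on $\RR^3$ which equals $1$ on $\mathcal K\times[-\frac1{100},\frac1{100}]$ and is supported in the set where $|u_1|,|u_2|<5$, $u_2-u_1>\frac14$ and $|u_3|<\frac1{50}$.
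Lemma~\ref{lem:fourier} with $P=10$ gives coefficients $\alpha_{g,m,m',\mathbf n}$ such that, up to a negligible error,
\[
 W_{g,m,m'}(u_1,u_2)=\sum_{\substack{\mathbf n\in\ZZ^2\\|\mathbf n|\le t^\ve}}\alpha_{g,m,m',\mathbf n}U_{\mathbf n}(u_1,u_2,u_g),
\]
where $U_{\mathbf n}(\mathbf u)=W_0(\mathbf u)e((n_1u_1+n_2u_2)/10)$.
Define
\[
 \nu_{h,m,m',\mathbf n}=\sum_{g}\alpha_{g,m,m',\mathbf n}\,\delta_{u_g},
\]
the sum being over the pieces $g$ to which $h$ is attached.
Each piece takes $O(t^\ve)$ operations, so all these discrete measures can be listed in $O(t^{1+\ve})$ operations.
Summing over $g$, we obtain, up to a negligible error,
\[
 I=\sum_{h,m,m',\mathbf n}\iiint U_{\mathbf n}(\mathbf u)e(X\Psi(\mathbf u))\dd\mu^{f_1}_{h,m}(u_1)\dd\overline{\mu^{f_2^*}_{h,m'}}(u_2)\dd\nu_{h,m,m',\mathbf n}(u_3).
\]

This sum has $O(t^\ve)$ terms.
The mixed derivatives
\[
 \partial_1\partial_2\Psi=\frac1{(u_2-u_1)^2},\quad
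 \partial_1\partial_3\Psi=\frac1{(1-u_1u_3)^2},\quad
 \partial_2\partial_3\Psi=\frac1{(1-u_2u_3)^2}
\]
are bounded away from zero near the support of $W_0$.
Since $X\asymp M^3$, Proposition~\ref{prop:forms}(ii) computes each term in $O(M^4t^\ve)=O(t^{4/3+\ve})$ operations.
The theorem now follows from Proposition~\ref{prop:integral}.
\end{proof}

\section{Degree two}\label{sec:two}

We finish with the standard $L$-function, for which part (i) of Proposition~\ref{prop:forms} is enough.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take $V=\mathcal W_f$ in \eqref{eq:G}.
For large $\re z$, termwise integration of \eqref{eq:expansion} gives
\begin{equation}\label{eq:ray}
 \int_0^\infty(\rho x)^{k/2}f(-x+i\rho x)\,x^z\frac{\mathrm dx}x=G(z)L(z+\tfrac12,f).
\end{equation}
The form $f$ decays exponentially at the cusps $0$ and $\infty$, so the left side is entire.
Hence \eqref{eq:ray} holds at $z=it$.
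By Lemma~\ref{lem:mellin}, the number $G(it)$ is cheap and has modulus $\asymp t^{-1/2}$.
It therefore suffices to compute the integral at $z=it$.

Put $\tau=-x+i\rho x$.
We have $\im\tau\gg x/t$ and $\im(-1/\tau)\gg1/(tx)$.
The decay at the two cusps thus shows that the ranges $x\ge t^2/2$ and $x\le2t^{-2}$ are negligible.

Take $K=t^{1/2}$ and $M=\lceil K^{1/3}\rceil$.
Insert the functions $\chi(K\log x-j)$ with $|j|\le2K\log t$, whose sum is $1$ on the remaining range.
In the $j$-th piece put $x_j=\exp(j/K)$ and substitute $x=x_j(1-w/K)$, so that $|w|\le2$.
Then
\[
 \tau=g_j\Big(w+\frac{iy(w)}K\Big),\qquad g_j=\mathsf n(-x_j)\mathsf a(x_j/K),\quad y(w)=2\pi y_0\Big(1-\frac wK\Big).
\]
Moreover $x^{it}=x_j^{it}e(K\phi(w))$, where
\[
 \phi(w)=\frac K{2\pi}\log\Big(1-\frac wK\Big)
\]
has bounded derivatives of every order.
The piece is therefore
\[
 \int(f|g_j)\big(w+iy(w)/K\big)\,e(K\phi(w))\,W_j(w)\dd w,
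\]
where $W_j$ is an explicit weight whose derivatives of each order are $O(t^C)$.

Let $h$ and $r$ be attached to $g_j$ by Proposition~\ref{prop:move}.
Substitute $u=r(w)$, and apply first \eqref{eq:riemann} and then \eqref{eq:move}.
Up to a negligible error, the piece becomes
\[
 \sum_{m\in\mathcal M}\int W_{j,m}(u)\,e\big(K\phi(r^{-1}(u))\big)\dd\mu^f_{h,m}(u),
\]
where the $W_{j,m}$ are weights and $\phi\circ r^{-1}$ is a phase.

Only $O(t^\ve)$ measures \eqref{eq:measures} occur, so the precomputations in Proposition~\ref{prop:forms}(i) take $O(M^4t^\ve)$ operations in all.
Each of the $O(K\log t)$ pieces then takes $O(Mt^\ve)$ operations.
The total is $O(K^{4/3}t^\ve)=O(t^{2/3+\ve})$.
\end{proof}

\end{document}
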